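\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[left=3.2cm,top=2.5cm,right=3.2cm,bottom=2.5cm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\hd}{\dim_H}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title{Large sets avoiding parabolic patterns.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a compact planar set of Hausdorff dimension at least $7/4$ in which no two distinct points differ by a vector $(z,z^2)$, and we prove that no such set has dimension greater than $1.7502$. This determines, up to $0.0002$, the threshold in the continuous S\'ark\"ozy problem of Kuca, Orponen and Sahlsten. The same bounds hold for every smooth curve with non-zero curvature at the origin. For the paraboloid in $\R^d$ we find the threshold exactly when $d\geq 5$, and up to $0.0005$ when $d=3,4$.
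\end{abstract}

\maketitle

\section{Introduction.}

By the theorem of Furstenberg \cite{Fur} and S\'ark\"ozy \cite{Sar}, a subset of $\{1,\dots,N\}$ in which no two distinct elements differ by a square has $o(N)$ elements. Such a set can nevertheless be quite large: Ruzsa \cite{Ruz} found examples with more than $N^{0.733}$ elements for all large $N$.

In this work we study a continuous version of the problem, where size is measured by the Hausdorff dimension $\hd$. Throughout, $d=n+1\geq 2$, and points of $\R^d$ are written $(z,h)$ with $z\in\R^n$ and $h\in\R$.

\begin{definition}
Let $\cS\subseteq\R^d$. A set $E\subseteq\R^d$ avoids $\cS$ if $x-y\notin\cS$ for all distinct $x,y\in E$. The threshold of $\cS$ is
$$s(\cS):=\sup\{\hd E:\ E\subseteq\R^d \text{ is compact and avoids }\cS\}.$$
\end{definition}

\begin{definition}
A set $\cS\subseteq\R^d$ containing the origin is elliptic if, in some neighbourhood of the origin, it is a $C^\infty$ hypersurface whose second fundamental form at the origin is definite.
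\end{definition}

The main example is the paraboloid $\mathbb{P}_d:=\{(z,|z|^2):z\in\R^n\}$. Spheres passing through the origin are also elliptic.

Linear patterns have no non-trivial threshold. After work of Keleti \cite{Kel}, Maga \cite{Mag} and M\'ath\'e \cite{Mat}, Yavicoli \cite{Yav} showed that countably many of them can be avoided by a compact set of positive $\mathcal{H}^g$-measure, for any prescribed dimension function $g$ with $t^d/g(t)\to0$ as $t\to0^+$.

Curvature changes this. Kuca, Orponen and Sahlsten \cite{KOS} proved that $s(\mathbb{P}_2)\leq 2-\varepsilon$ for some $\varepsilon>0$, and Bruce and Pramanik \cite{BP} extended this to curves of finite type. The value of $s(\mathbb{P}_2)$ was left open.

Two simple facts point to the value $3/2$. If $q$ is odd, Gauss sums show that every subset of $\mathbb{F}_q^2$ with more than $Cq^{3/2}$ elements contains two points differing by some $(z,z^2)\neq 0$. Also, the graph $\{(f(h),h)\}$ of a $\frac12$-H\"older function with small constant avoids $\mathbb{P}_2$, and such graphs can have dimension $3/2$. We are not aware of any earlier example of larger dimension.

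It turns out that $3/2$ is not the answer. Put
$$s_d:=d-\min\left\{1,\frac{d-1}{4}\right\},$$
so that $s_2=7/4$, $s_3=5/2$, $s_4=13/4$, and $s_d=d-1$ for $d\geq5$.

\begin{mainthm}\label{lower}
For every elliptic set $\cS\subseteq\R^d$ there is a compact set $E\subseteq\R^d$ which avoids $\cS$ and satisfies $\hd E\geq s_d$.
\end{mainthm}

\begin{mainthm}\label{upper}
Let $\varepsilon_2=0.0002$, $\varepsilon_3=\varepsilon_4=0.0005$, and $\varepsilon_d=0$ for $d\geq5$. If $\cS\subseteq\R^d$ is elliptic and $E\subseteq\R^d$ is a Borel set with $\hd E>s_d+\varepsilon_d$, then $x-y\in\cS$ for some distinct $x,y\in E$.
\end{mainthm}

In particular,
$$1.75\leq s(\mathbb{P}_2)\leq 1.7502,\qquad\text{and}\qquad s(\mathbb{P}_d)=d-1\ \text{ for } d\geq5.$$

\begin{remark}
For $d=2,3,4$ we fall short of the exact value. We expect it to be $s_d$, but we cannot remove $\varepsilon_d$. Remark \ref{limit} shows where our argument stops.
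\end{remark}

The proof of Theorem \ref{lower} shares a feature with the construction of \cite{Yav}, which goes back to Keleti. There, cubes are centred on lattices chosen so that, after scaling, the function defining the pattern takes values in $\Z+\frac12$ at the centres. The cubes are so small that this gap at zero survives on all of their points. The shift by $\frac12$ needs a different lattice for each role in the pattern, and so the tuples of cubes are treated one after another, at sparse scales. Here we treat all pairs at once, and repeat the same step at every scale. The lattice is the ring of integers of a totally real field, the gap comes from the norm, and the trace takes over the role of the shift.

The use of elements of trace zero as a large set without square differences is not ours. It comes from Pohoata's construction for the minimal distance problem \cite{Poh}, which follows the use of Ruzsa's sets by Hunter, Pohoata, Verstraete and Zhang \cite{HPVZ}. For $n=1$, Lemma \ref{lattice} is essentially that construction. Logunov and Zakharov \cite{LZ} used a self-affine iteration for the same discrete problem. We add two steps. Each cube is cut into a column of flat boxes, and these boxes are then moved slightly so that Falconer's dimension formula applies. The second step is what takes the dimension beyond $3/2$.

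The proof of Theorem \ref{upper} is a scale-invariant form of the positivity method of Kamae and Mend\`es France \cite{KM}; see \cite{OV} for its use in Euclidean space. It consists of finding a measure on the paraboloid whose Fourier transform has positive real part.

Theorem \ref{lower} is proved in Section \ref{seclower} and Theorem \ref{upper} in Section \ref{secupper}. Section \ref{secapp} collects some consequences.

\section{The proof of Theorem \ref{lower}}\label{seclower}

We begin with some preliminaries. Invertible linear maps commute with taking differences and preserve dimension. So, in both theorems, we may assume that near the origin $\cS$ is the graph of a smooth function
\begin{equation}\label{normal}
\gamma(z)=|z|^2+O(|z|^3).
\end{equation}
We write
$$P(z,h):=h-|z|^2,\qquad D_r(z,h):=(rz,r^2h),\qquad \Omega:=[-2,2]^d.$$
Note that $P\circ D_r=r^2P$.

We need the following special case of Falconer's theorem on self-affine sets \cite{Fal}.

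\begin{proposition}\label{falconer}
Let $T$ be an invertible linear map of $\R^d$ with singular values $\frac13>\alpha_1\geq\dots\geq\alpha_d$. Suppose that $s\in[d-1,d]$ and
$$N\alpha_1\cdots\alpha_{d-1}\alpha_d^{s-d+1}\geq1.$$
Then, for Lebesgue almost every $(t_1,\dots,t_N)\in\R^{dN}$, the attractor of the maps $x\mapsto Tx+t_i$ has Hausdorff dimension at least $s$.
\end{proposition}

The next lemma provides the centres of the cubes.

\begin{lemma}\label{lattice}
Let $\eta>0$. There are arbitrarily small $\delta>0$ and finite sets $\cP\subseteq[-1,1]^d$ such that $\#\cP\geq\delta^{-(n/2+1-\eta)}$ and
$$|P(p-p')|\geq\delta\quad\text{for all distinct }p,p'\in\cP.$$
\end{lemma}

\begin{proof}
Fix a totally real number field of degree $m>1/\eta$, for instance $\Q(\cos(2\pi/\ell))$ for a large prime $\ell$. Let $\cO$ be its ring of integers, $\sigma_1,\dots,\sigma_m$ its embeddings into $\R$, and $\Tr=\sum_j\sigma_j$ the trace. For large $Q$, let
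\begin{align*}
X&:=\{x\in\cO:\ |\sigma_j(x)|\leq Q\text{ for all }j\},\\
Y&:=\{y\in\cO:\ \Tr y=0,\ |\sigma_j(y)|\leq Q^2\text{ for all }j\}.
\end{align*}
The group $\cO$ has rank $m$, and its elements of trace zero form a subgroup of rank $m-1$. Hence $\#X\geq c_0Q^m$ and $\#Y\geq c_0Q^{2m-2}$, with $c_0>0$ depending only on the field. Define
$$\cP:=\left\{\left(\frac{\sigma_1(x_1)}{Q},\dots,\frac{\sigma_1(x_n)}{Q},\frac{\sigma_1(y)}{Q^2}\right):\ x_1,\dots,x_n\in X,\ y\in Y\right\}.$$

Let $p\neq p'$ correspond to $(x,y)$ and $(x',y')$. Then $P(p-p')=Q^{-2}\sigma_1(w)$, where
$$w:=(y-y')-\sum_{i=1}^n(x_i-x_i')^2\in\cO.$$
If $x=x'$, then $w=y-y'\neq0$. If $x\neq x'$, then
$$\Tr w=-\sum_{i,j}\sigma_j(x_i-x_i')^2<0,$$
so again $w\neq0$. Therefore $\prod_j|\sigma_j(w)|\geq1$. Each factor is at most $(4n+2)Q^2$, and we get
$$|P(p-p')|\geq(4n+2)^{1-m}Q^{-2m}=:\delta.$$
Finally, $\#\cP\geq c_0^{n+1}Q^{mn+2m-2}$, which is a constant multiple of $\delta^{-(n/2+1-1/m)}$. Since $1/m<\eta$, the lemma follows by taking $Q$ large.
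\end{proof}

\begin{proposition}\label{selfaffine}
Let $d\leq4$ and $n\leq s<s_d$. There exist $\kappa>0$ and a self-affine compact set $E\subseteq\Omega$ with $\hd E\geq s$ such that
\begin{equation}\label{margin}
|P(z,h)|>\kappa|z|^2\quad\text{for all }(z,h)\in(E-E)\setminus\{0\}.
\end{equation}
\end{proposition}

\begin{proof}
Since $s_d=1+3n/4$, we can fix $\eta>0$ with $2s-n<n/2+2-\eta$. Take $\delta<1$ and $\cP$ from Lemma \ref{lattice}, and put
$$r:=\frac{\delta}{49n},\qquad L:=43n,\qquad J:=\left\lfloor\frac1{Lr}\right\rfloor\geq\frac1{2Lr}.$$
Our index set consists of the pairs $i=(p,j)$ with $p\in\cP$ and $0\leq j<J$. It has $N=J\,\#\cP$ elements, so $Nr^{2s-n}\geq1$ if $\delta$ is small enough. For $i=(p,j)$ let
$$q_i:=p+(0,jLr^2).$$

The singular values of $D_r$ are $r,\dots,r,r^2$. By Proposition \ref{falconer}, we can choose $t_i$ with $|t_i-q_i|_\infty<r^2$ such that the attractor $E$ of the maps $f_i(x):=D_rx+t_i$ has $\hd E\geq s$.

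Every point of $f_i(\Omega)$ has the form
\begin{equation}\label{box}
q_i+(e,e')\quad\text{with }|e|_\infty\leq3r,\ |e'|\leq3r^2.
\end{equation}
As $jLr^2\leq r$, this point is within distance $4r$ of $p$ in the maximum norm. In particular $f_i(\Omega)\subseteq\Omega$, and so $E\subseteq\Omega$.

\medskip
\textbf{Claim:} If $i\neq i'$, then $P$ does not vanish on $f_i(\Omega)-f_{i'}(\Omega)$.

Write $i=(p,j)$ and $i'=(p',j')$, and let $v=(z,h)$ belong to this set.

Suppose first that $p=p'$. Then $j\neq j'$, and \eqref{box} gives
$$|h|\geq(L-6)r^2>36nr^2\geq|z|^2.$$

Suppose now that $p\neq p'$. Then $v=p-p'+e$ with $|e|_\infty\leq8r\leq1$. Since $|p-p'|_\infty\leq2$, we have
$$|P(v)-P(p-p')|\leq8r+n\cdot8r\cdot5\leq48nr<\delta.$$
By the choice of $\cP$, it follows that $P(v)\neq0$. This proves the claim.

\medskip
The union $W$ of the sets $f_i(\Omega)-f_{i'}(\Omega)$ over $i\neq i'$ is compact. By the claim, there is $\kappa>0$ such that $|P(z,h)|>\kappa|z|^2$ on $W$, and this inequality is invariant under $D_r$. If $x,y\in E$ are distinct, consider the first place where their symbolic codes differ. We find that $x-y\in D_r^kW$ for some $k\geq0$, and \eqref{margin} follows.
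\end{proof}

We can now prove the first theorem.

\begin{proof}[Proof of Theorem \ref{lower}]
If $d\geq5$, a small closed ball in the hyperplane $\{h=0\}$ avoids $\cS$, because $\gamma(z)>0$ for small $z\neq0$.

Let $d\leq4$. For each large $k$, take $E_k$ and $\kappa_k$ from Proposition \ref{selfaffine}, with $\hd E_k\geq s_d-1/k$. By \eqref{normal}, we can choose $\rho_k>0$ such that $\rho_k^2\leq4^{-k}/(100n)$ and
$$\big|\gamma(z)-|z|^2\big|\leq\kappa_k|z|^2\quad\text{for }|z|\leq4\sqrt n\,\rho_k.$$
Define
$$F_k:=D_{\rho_k}E_k+(0,4^{-k}),\qquad E:=\{0\}\cup\bigcup_{k\geq k_0}F_k.$$
The set $E$ is compact and $\hd E\geq s_d$. We take $k_0$ so large that $E-E$ lies in a neighbourhood of the origin where $\cS$ is the graph of $\gamma$ and $|\gamma(z)|\leq2|z|^2$.

Each $F_k$ avoids $\cS$, by \eqref{margin} and the choice of $\rho_k$. If $x\in F_k$, and either $y=0$ or $y\in F_l$ with $l>k$, then $(z,h)=x-y$ satisfies
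$$|h|\geq0.71\cdot4^{-k}\quad\text{and}\quad|z|^2\leq0.16\cdot4^{-k}.$$
Thus $|h|>2|z|^2$, and neither $x-y$ nor $y-x$ belongs to $\cS$.
\end{proof}

\section{The proof of Theorem \ref{upper}}\label{secupper}

We fix two exponents $a,c$ with $a+c=n/2$, as follows.
\begin{itemize}
\item[(i)] If $n\geq4$, then $a$ is any number in $(0,1)$. In this case $c>1$.
\item[(ii)] If $n\leq3$, then $a=\frac n4-\varepsilon_d$ and $c=\frac n4+\varepsilon_d$. In this case $c<1$.
\end{itemize}
In both cases $0<a<\min\{1,c,n/4\}$. It is enough to prove the conclusion of the theorem when $\hd E>d-a$.

Constants in this section may depend on $d$, $a$ and $\cS$. We use the convention $\widehat\mu(\zeta)=\int e^{i\zeta\cdot x}\,d\mu(x)$, and for $\zeta=(\xi,\eta)\in\R^n\times\R$ we put
$$\|\zeta\|:=\max\{|\xi|,|\eta|^{1/2}\}.$$
The function $\|\zeta\|^{-2a}$ is locally integrable, since $2a<n+2$.

Let $\nu$ be the measure on $\mathbb{P}_d$ given by
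$$\int f\,d\nu:=\int_{\R^n}f(z,|z|^2)\,|z|^{-2c}\,dz.$$
Its Fourier transform is governed by the function
$$G_{a,c}(\lambda):=\int_0^1t^{a-1}(1-t)^{c-1}\cos\left(\lambda t-\frac{\pi a}2\right)dt,\qquad\lambda\geq0.$$

\begin{lemma}\label{transform}
The Fourier transform of the tempered measure $\nu$ is a function. For $\eta\neq0$,
$$\re\widehat\nu(\xi,\eta)=\frac{\pi^{n/2}}{\Gamma(c)}\,|\eta|^{-a}\,G_{a,c}\left(\frac{|\xi|^2}{4|\eta|}\right).$$
\end{lemma}

\begin{proof}
For $\re\Lambda\geq0$ let
$$F(\Lambda):=\int_0^1t^{a-1}(1-t)^{c-1}e^{-\Lambda t}\,dt.$$
Suppose $|\Lambda|\geq2$, and put $b=1/|\Lambda|$. The intervals $[0,b]$ and $[1-b,1]$ contribute $O(b^a+b^c)$. On $[b,1-b]$, the maximum and the total variation of $t^{a-1}(1-t)^{c-1}$ are $O(b^{a-1})$, so integration by parts gives a contribution $O(b^a)$. Hence $|F(\Lambda)|\leq C(1+|\Lambda|)^{-a}$ for all $\Lambda$ with $\re\Lambda\geq0$.

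For $w>0$, we use $|z|^{-2c}=\Gamma(c)^{-1}\int_0^\infty u^{c-1}e^{-u|z|^2}du$ and then substitute $t=w/(u+w)$:
\begin{align*}
\int_{\R^n}|z|^{-2c}e^{-w|z|^2+i\xi\cdot z}\,dz
&=\frac{\pi^{n/2}}{\Gamma(c)}\int_0^\infty\frac{u^{c-1}}{(u+w)^{n/2}}\,e^{-\frac{|\xi|^2}{4(u+w)}}\,du\\
&=\frac{\pi^{n/2}}{\Gamma(c)}\,w^{-a}F\left(\frac{|\xi|^2}{4w}\right).
\end{align*}
By analytic continuation, the first and last expressions agree for $\re w>0$.

Taking $w=\tau-i\eta$ with $\tau>0$, we obtain the Fourier transform of $e^{-\tau|z|^2}\nu$. It is bounded by $C(|w|+|\xi|^2)^{-a}\leq C\|\zeta\|^{-2a}$, so we can let $\tau\to0$ by dominated convergence. For $\eta>0$ the limit is
$$\frac{\pi^{n/2}}{\Gamma(c)}\,\eta^{-a}e^{i\pi a/2}F\left(\frac{i|\xi|^2}{4\eta}\right),$$
and changing the sign of $\eta$ conjugates this value. Taking real parts finishes the proof.
\end{proof}

The next lemma is the only place where the numbers $\varepsilon_d$ matter.

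\begin{lemma}\label{positive}
There is $\kappa>0$ such that $G_{a,c}(\lambda)\geq\kappa(1+\lambda)^{-a}$ for all $\lambda\geq0$.
\end{lemma}

\begin{proof}
We first consider arbitrary exponents $0<a<c\leq1$, and write $G=G_{a,c}$. For $\lambda>0$, we move the path in $\int_0^1t^{a-1}(1-t)^{c-1}e^{-i\lambda t}dt$ to the half-lines $t=-iu$ and $t=1-iu$, $u>0$. The integral becomes $e^{-i\pi a/2}A+e^{i\pi c/2-i\lambda}B$, where
\begin{align*}
A&:=\int_0^\infty e^{-\lambda u}u^{a-1}(1+iu)^{c-1}\,du,\\
B=B_1+iB_2&:=\int_0^\infty e^{-\lambda u}u^{c-1}(1-iu)^{a-1}\,du.
\end{align*}
Therefore
\begin{equation}\label{contour}
G(\lambda)=\re A+B_1\cos\psi+B_2\sin\psi,\qquad\psi:=\lambda-\frac{\pi(a+c)}2.
\end{equation}

We have $|B|\leq\Gamma(c)\lambda^{-c}$, and $\lambda^aA\to\Gamma(a)$ as $\lambda\to\infty$. Thus $\lambda^aG(\lambda)\to\Gamma(a)$. Since $G$ is continuous, the required bound follows once we know that $G>0$ everywhere. This is clear when $\psi\leq0$, because then $|\lambda t-\pi a/2|<\pi/2$ for $0<t<1$.

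\medskip
\textbf{Case (i).} Suppose first that $c=1$. If $\psi>0$ then $\lambda>1$, and since $\Gamma(a)>1$,
$$G_{a,1}(\lambda)\geq\re A-|B|\geq\Gamma(a)\lambda^{-a}-\lambda^{-1}>0.$$
So the bound holds for $G_{a,1}$. For $c>1$ it follows from the identity
$$G_{a,c}(\lambda)=(c-1)\int_0^1(1-T)^{c-2}\,T^a\,G_{a,1}(\lambda T)\,dT,$$
which is obtained by writing $(1-t)^{c-1}=(c-1)\int_t^1(1-T)^{c-2}dT$.

\medskip
\textbf{Case (ii).} Put $\epsilon:=c-a=2\varepsilon_d$ and $\theta:=\arctan u$. Then
\begin{align*}
\re(1+iu)^{c-1}&=(\cos\theta)^{1-c}\cos((1-c)\theta)=:g(u),\\
(1-iu)^{a-1}&=(\cos\theta)^{1-a}e^{i(1-a)\theta}.
\end{align*}
In particular $B_1,B_2>0$. Both $g(u)$ and $\re(1-iu)^{a-1}$ are at least $\cos^2\theta=1/(1+u^2)$. Using $u\cos\theta=\sin\theta$ and $\cos((1-a)\theta)\leq\cos((1-c)\theta)$, we find
\begin{equation}\label{gain}
\re A-B_1\geq\int_0^\infty e^{-\lambda u}u^{a-1}g(u)\big(1-(\sin\theta)^\epsilon\big)\,du>0.
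\end{equation}
By \eqref{contour}, this gives $G(\lambda)>0$ whenever $0\leq\psi\leq\pi$.

It remains to consider $\lambda\geq\lambda_0:=\pi(1+n/4)>3.9$. For $u\leq1$ we have
$$1-(\sin\theta)^\epsilon\geq1-u^\epsilon\geq\epsilon u^\epsilon\log(1/u).$$
We restrict the integral in \eqref{gain} to $u=v/\lambda$ with $0<v<1$. For these values $\log(1/u)\geq1+\log(1/v)$, and
$$e^{-v}g(v/\lambda)\geq e^{-v-v^2/2}\geq1-v.$$
It follows that $\re A-B_1\geq\epsilon M\lambda^{-c}$, where
$$M:=\int_0^1(1-v)v^{c-1}\Big(1+\log\frac1v\Big)dv=\frac1c-\frac1{c+1}+\frac1{c^2}-\frac1{(c+1)^2}.$$

On the other hand, $\sin((1-a)\theta)\leq(1-a)u$ and $1/(1+u^2)\geq1-u^2$, so
\begin{align*}
B_2&\leq(1-a)\,c\,\Gamma(c)\lambda^{-c-1},\\
B_1&\geq\Gamma(c)\lambda^{-c}\left(1-\frac{c(c+1)}{\lambda^2}\right)\geq0.9\,\Gamma(c)\lambda^{-c}.
\end{align*}
As $c\,\Gamma(c)\leq1$, we obtain
$$|B|-B_1\leq\frac{B_2^2}{2B_1}\leq M'\lambda^{-c},\qquad M':=\frac{(1-a)^2c}{1.8\,\lambda_0^2}.$$
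Hence $G(\lambda)\geq\re A-|B|\geq(\epsilon M-M')\lambda^{-c}$. The following values show that this is positive.
$$\begin{array}{c|ccc|cc}
n&a&c&\epsilon&\epsilon M&M'\\\hline
1&0.2498&0.2502&0.0004&>0.0074&<0.0051\\
2&0.4995&0.5005&0.001&>0.0048&<0.0032\\
3&0.7495&0.7505&0.001&>0.0022&<0.0009
\end{array}$$
This completes the proof.
\end{proof}

Lemmas \ref{transform} and \ref{positive} give a constant $\kappa_0>0$ such that
\begin{equation}\label{main}
\re\widehat\nu(\zeta)\geq\kappa_0\|\zeta\|^{-2a}\quad\text{for almost every }\zeta.
\end{equation}

\begin{lemma}\label{energy}
Let $\mu$ be a probability measure on $\R^d$ such that $\mu(B(x,r))\leq Cr^s$ for all $x$ and $r$, where $s>d-a$. Then $\int\|\zeta\|^{-2a}|\widehat\mu(\zeta)|^2\,d\zeta<\infty$.
\end{lemma}

\begin{proof}
Fix $\varphi\in C_c^\infty(\R^d)$ with $\varphi\geq0$, $\widehat\varphi\geq0$, and $\widehat\varphi(\zeta)\geq1$ for $\|\zeta\|\leq1$. For $R\geq1$, any translate of $D_{1/R}(\operatorname{supp}\varphi)$ is covered by $O(R^n)$ balls of radius $R^{-2}$. By Parseval's formula,
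\begin{align*}
\int_{\|\zeta\|\leq R}|\widehat\mu|^2&\leq\int\widehat\varphi(D_{1/R}\zeta)\,|\widehat\mu(\zeta)|^2\,d\zeta\\
&=(2\pi)^dR^{n+2}\iint\varphi(D_R(x-y))\,d\mu(x)\,d\mu(y)\leq CR^{2d-2s}.
\end{align*}
We multiply by $R^{-2a}$ and sum over dyadic $R$. The region $\|\zeta\|\leq1$ contributes a finite amount.
\end{proof}

Finally, we recall the standard estimate for curved hypersurfaces \cite[Chapter VIII]{Ste}. If $\beta\in C_c^\infty(\R^n)$, and $g$ is real and smooth with $|\det D^2g|\geq1$ on a fixed neighbourhood of the support of $\beta$, then
\begin{equation}\label{decay}
\left|\int e^{i(\xi\cdot u+\eta g(u))}\beta(u)\,du\right|\leq C(1+|\xi|+|\eta|)^{-n/2}.
\end{equation}
Here $C$ depends only on $\beta$, the neighbourhood, and bounds for finitely many derivatives of $g$.

\begin{proof}[Proof of Theorem \ref{upper}]
Fix a smooth function $\chi\geq0$ supported in $\{\frac12\leq|z|\leq2\}$, with $\sum_{j\in\Z}\chi(2^jz)=1$ for $z\neq0$. Let $\nu_j:=\chi(2^jz)\nu$. For large $j$, let $\nu_j'$ be the corresponding measure on $\cS\setminus\{0\}$:
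$$\int f\,d\nu_j':=\int f(z,\gamma(z))\,\chi(2^jz)\,|z|^{-2c}\,dz.$$

Put $\gamma_j(u):=4^j\gamma(2^{-j}u)$. Since $n-2c=2a$, a change of variables gives
$$\widehat{\nu_j'}(\xi,\eta)=2^{-2aj}\int e^{i(2^{-j}\xi\cdot u+4^{-j}\eta\gamma_j(u))}\chi(u)|u|^{-2c}\,du.$$
The same formula holds for $\widehat{\nu_j}$, with $|u|^2$ in place of $\gamma_j(u)$. By \eqref{normal}, $\gamma_j(u)-|u|^2=O(2^{-j})$ in every $C^k$ norm on $\{|u|\leq3\}$. Write $t_j:=2^{-j}\|\zeta\|$. From \eqref{decay} and the inequality $|e^{ix}-e^{iy}|\leq|x-y|$ we get
\begin{align}
|\widehat{\nu_j}(\zeta)|,\ |\widehat{\nu_j'}(\zeta)|&\leq C\|\zeta\|^{-2a}\min\{t_j^{2a},t_j^{2a-n/2}\},\label{size}\\
|\widehat{\nu_j'}(\zeta)-\widehat{\nu_j}(\zeta)|&\leq C\|\zeta\|^{-2a}\,2^{-j}\,t_j^{2a+2}.\label{close}
\end{align}
As $0<2a<n/2$, the right-hand side of \eqref{size} has sum $O(\|\zeta\|^{-2a})$ over $j\in\Z$. In particular, $\widehat\nu=\sum_j\widehat{\nu_j}$ almost everywhere.

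Given $T\geq1$, we apply \eqref{close} when $t_j\leq T$ and \eqref{size} when $t_j>T$. This gives
$$\sum_{j\geq j_0}|\widehat{\nu_j'}(\zeta)-\widehat{\nu_j}(\zeta)|\leq C\|\zeta\|^{-2a}\big(2^{-j_0}T^{2a+2}+T^{2a-n/2}\big).$$
We choose first $T$ and then $j_0$ so large that this is at most $\frac{\kappa_0}2\|\zeta\|^{-2a}$. Define $\omega_j:=\nu_j$ for $j<j_0$, and $\omega_j:=\nu_j'$ for $j\geq j_0$. By \eqref{main},
\begin{equation}\label{hybrid}
\re\sum_{j\in\Z}\widehat{\omega_j}(\zeta)\geq\frac{\kappa_0}2\|\zeta\|^{-2a}\quad\text{for almost every }\zeta.
\end{equation}

Suppose now that $E$ is a Borel set with $\hd E>d-a$ which avoids $\cS$. By Frostman's lemma, there is a compact set $K\subseteq E$ of diameter less than $2^{-j_0}$ carrying a probability measure $\mu$ as in Lemma \ref{energy}.

\medskip
\textbf{Claim:} $\int\widehat{\omega_j}\,|\widehat\mu|^2=0$ for every $j\in\Z$.

The compact sets $\operatorname{supp}\omega_j$ and $K-K$ are disjoint. For $j\geq j_0$ this holds because $E$ avoids $\cS$. For $j<j_0$ it holds because $|z|\geq2^{-j_0}$ on $\operatorname{supp}\omega_j$. Take $\phi\in C_c^\infty(\R^d)$ with $\int\phi=1$, and let $\phi_\delta:=\delta^{-d}\phi(\cdot/\delta)$. For small $\delta$,
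$$0=\iint(\omega_j*\phi_\delta)(x-y)\,d\mu(x)\,d\mu(y)=(2\pi)^{-d}\int\widehat{\omega_j}(\zeta)\,\widehat\phi(\delta\zeta)\,|\widehat\mu(\zeta)|^2\,d\zeta.$$
By \eqref{size} and Lemma \ref{energy}, we can let $\delta\to0$. This proves the claim.

\medskip
The same two estimates allow us to sum over $j$ under the integral sign. Using \eqref{hybrid}, we conclude that
$$0=\re\int\sum_j\widehat{\omega_j}\,|\widehat\mu|^2\geq\frac{\kappa_0}2\int\|\zeta\|^{-2a}|\widehat\mu(\zeta)|^2\,d\zeta>0.$$
This contradiction proves the theorem.
\end{proof}

\begin{remark}\label{limit}
Let $n\leq3$. To reach $s_d$ with this argument we would need Lemma \ref{positive} for $a$ arbitrarily close to $n/4$, and that is false. Indeed, for $a=c=n/4$ formula \eqref{contour} still holds, and $A=\overline B$. So $G=B_1(1+\cos\psi)+B_2\sin\psi$, which is negative for $\psi$ slightly larger than $\pi$. By continuity, $G$ also takes negative values for $a$ near $n/4$.
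\end{remark}

\section{Applications}\label{secapp}

We end with some consequences of the two theorems. The first concerns the constant of \cite{KOS}.

\begin{corollary}\label{kos}
Let $\varepsilon^*$ be the largest number such that every compact set $E\subseteq\R^2$ containing no pair $\{x,x+(z,z^2)\}$ with $z\neq0$ satisfies $\hd E\leq2-\varepsilon^*$. Then $0.2498\leq\varepsilon^*\leq0.25$.
\end{corollary}

\begin{proof}
Apply Theorems \ref{lower} and \ref{upper} to $\mathbb{P}_2$.
\end{proof}

\begin{corollary}
For $E\subseteq\R^2$, consider the set of parabolic slopes
$$\Pi(E):=\left\{\frac{x_2-y_2}{(x_1-y_1)^2}:\ x,y\in E,\ x_1\neq y_1\right\}.$$
If $E$ is a Borel set with $\hd E>1.7502$, then $\Pi(E)$ contains every non-zero real number. For every $s<7/4$ there is a self-affine set $E$ with $\hd E\geq s$ such that $\Pi(E)$ misses an open interval around $1$.
\end{corollary}

\begin{proof}
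For each $t\neq0$, the parabola $\{(z,tz^2):z\in\R\}$ is elliptic, so Theorem \ref{upper} gives the first statement. The second is Proposition \ref{selfaffine}.
\end{proof}

\begin{corollary}
Let $d\geq5$, and let $E\subseteq\R^d$ be a Borel set with $\hd E>d-1$. Then for every $v\neq0$ there are distinct $x,y\in E$ with $|x-y-v|=|v|$. The bound $d-1$ cannot be lowered.
\end{corollary}

\begin{proof}
The sphere with centre $v$ and radius $|v|$ is elliptic, and $\varepsilon_d=0$. The hyperplane $v^\perp$ avoids this sphere.
\end{proof}

The last corollary limits the codimension in the theorem of Bruce and Pramanik \cite{BP} for the moment curve.

\begin{corollary}
For every $k\geq2$ there is a compact set in $\R^k$, of Hausdorff dimension at least $k-\frac14$, which avoids $\{(z,z^2,\dots,z^k):z\in\R\}$.
\end{corollary}

\begin{proof}
Let $E\subseteq\R^2$ be the set given by Theorem \ref{lower} for $\mathbb{P}_2$, and take $E\times[0,1]^{k-2}$. Its dimension is at least $\frac74+k-2$. If two of its points differ by $(z,z^2,\dots,z^k)$, then $(z,z^2)\in E-E$. Hence $z=0$, and the two points coincide.
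\end{proof}

\end{document}
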